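# Conformal inextendibility of black hole and big bang singularities in low regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schwarzschild singularity cannot be removed by a conformal rescaling, even if the extended metric is merely continuous and the conformal factor behaves arbitrarily near the singularity. The same holds for all non-flat vacuum Kasner spacetimes, for open sets of big bang spacetimes without symmetry, and for both singularities of every vacuum Bianchi IX spacetime other than Taub–NUT. Conformal maps are understood synthetically and need not be differentiable. Blow-up of the Weyl tensor is not sufficient for this conclusion. Apart from one resonant family of exponents, which we leave open, a Kasner spacetime with exponents $p_1\le\dots\le p_d<1$ has a continuous conformal extension through its singularity if and only if $p_1=\dots=p_{d-1}$. The main tool is a distortion theorem for almost conformal maps in Lorentzian signature.

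## 1 Introduction

A singularity of a spacetime need not be a singularity of its light cones. For example, the metric of a radiation-filled Friedmann universe continues smoothly through the big bang after a conformal rescaling. Penrose's Weyl curvature hypothesis [Pen79], in the form studied in [GW85, LT09], proposes that this property separates the initial singularity from those formed in gravitational collapse. Conformal factors are also used to move singularities to infinite distance [Bee76, BMR17]. Whether the light cones can be continued *through* a singularity is a different question, and its answer depends on the regularity one allows.

Manzano, Mosani, Sämann and Zoghlami [MMSZ25] recently developed a theory of conformal transformations that requires no differentiability, with a view to conformal boundaries and black holes in low regularity. Their conformal maps are homeomorphisms which preserve causality and reweight the lengths of causal curves by a continuous factor. For spacetimes this leads to the following notion.

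**Definition 1.1 (Continuous conformal extension).** Let $(M,g)$ be a smooth spacetime. A *continuous conformal extension* consists of a connected manifold $\widetilde M$ of the same dimension with a continuous Lorentzian metric $\widetilde g$, a topological embedding $\iota\colon M\to\widetilde M$, and a continuous function $\Omega\colon M\to(0,\infty)$, with the following properties. The open set $\iota(M)$ can be time oriented so that $\iota$ and $\iota^{-1}$ preserve future directed causal curves, and $L_{\widetilde g}(\iota\circ\gamma)=L_{\Omega^2g}(\gamma)$ for all such curves.

Every $C^1$ embedding with $\iota^*\widetilde g=\Omega^2g$ is an example. Nothing is assumed about $\Omega$ near the boundary of $\iota(M)$.

The case $\Omega\equiv1$ has been studied intensively in connection with strong cosmic censorship. Sbierski proved that the Schwarzschild spacetime is $C^0$-inextendible [Sbi18a, Sbi18b]. His method was adapted to Kasner spacetimes by Miethke [Mie24], and further black hole spacetimes are treated in [Mos26, MSS26]. Le [Le25] obtained criteria in terms of volumes of diamonds. These arguments measure lengths or volumes, which an unknown conformal factor destroys. The theory of conformal extensions in [LT09], on the other hand, needs curvature. To our knowledge it was not known whether the Schwarzschild singularity admits a continuous conformal extension.

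We show that it does not, and that this is the typical behaviour of spacelike singularities. Our main result, Theorem 3.9, assumes neither symmetry nor field equations. It excludes continuous conformal extensions in two situations:

- the geometry converges to a Kasner geometry whose exponents avoid two explicit families;
- the geometry comes close to a generic Kasner geometry infinitely often, as at an oscillatory singularity.

One of the two families really is extendible, although its anisotropic members have unbounded Weyl curvature.

The proof blows up a hypothetical extension near a boundary point. The conformal factor and the boost between the two geometries are both uncontrolled, and sequences of Lorentzian conformal maps can collapse onto light rays [Fra12]. We prevent this by a distortion theorem, which plays the role of the stability of Liouville's theorem in Euclidean space [Res94] and is proved by Zalcman's rescaling method [Zal75]. The limits of highly boosted regions are Penrose's plane waves [Pen76], in the description of [BBOP04]. For Schwarzschild some of these limits are flat, so no contradiction arises at any single scale. We obtain one from a monotonicity property across scales, in the spirit of Poincaré's theorem on difference equations.

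The paper is organised as follows. Section 2 collects facts on conformal maps and Kasner spacetimes. In Section 3, after an example, we prove the distortion theorem and the main result. Section 4 contains the applications, and Section 5 lists what remains open.

## 2 Preliminaries

Throughout, the spacetime dimension is $n=d+1\ge4$. Causal curves are continuous curves that have a locally Lipschitz parametrisation with causal velocity almost everywhere. They are future directed unless stated otherwise.

### 2.1 Minkowski space and conformal maps

Let $\eta$ be the Minkowski metric on $\mathbb R^n\ni x=(x^0,\vec x)$, and let $\mathbf e=(1,\vec 0)$. For $|\varepsilon|<1$ we write
$$x<_\varepsilon y\quad:\Longleftrightarrow\quad|\vec y-\vec x|<(1+\varepsilon)(y^0-x^0).$$
The diamonds $D(x,r):=I(x-r\mathbf e,x+r\mathbf e)$ are the balls of the norm $|x^0|+|\vec x|$. We use two classical results.

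**Theorem 2.1** ([HKM76, Mal77]; see [Bra25, §1.1] for this formulation). *A bijection between smooth distinguishing spacetimes of dimension $n\geq 3$ that preserves $\ll$ in both directions is a smooth conformal diffeomorphism.*

**Theorem 2.2** (Liouville's theorem, see [KR07]). *A conformal immersion of a connected open subset of Minkowski space into Minkowski space is the restriction of a Möbius map $\Xi$. We have $\Xi^*\eta=P^{-2}\eta$, where*
$$P(x)=a\,\eta(x,x)+\eta(b,x)+c,\qquad\eta(b,b)=4ac.\tag{1}$$
*The components of $P\,\Xi$ are polynomials of degree at most two, and*
$$\eta(\Xi x-\Xi y,\Xi x-\Xi y)=\frac{\eta(x-y,x-y)}{P(x)P(y)}.$$

We note three consequences. If $P$ has no zero in $\mathbb R^n$, then $P$ is constant and $\Xi$ is affine. The polynomial $s\mapsto P(s\mathbf e)$ has only real roots, since its discriminant is $|\vec b|^2$. Finally, if $P>0$ on $J(x,y)$, then $\Xi$ maps $I(x,y)$ onto a diamond, so that
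$$\Big(\int_{I(x,y)}P^{-n}\,dz\Big)^{2/n}=c_n\frac{|\eta(y-x,y-x)|}{P(x)P(y)}.\tag{2}$$

**Lemma 2.3.** *Let $W\subset T_qM$ be an open ball about $0$ on which $\exp_q$ is a local diffeomorphism, equipped with $\exp_q^*g$. Let $w\in W$, and let $O\subset W$ be open and contain a causal curve from $0$ to $w$. If all such curves in $O$ lie in one compact subset of $O$, then $O$ contains every causal curve in $W$ from $0$ to $w$.*

*Proof.* By the Gauss lemma, a causal curve starting at $0$ stays in the closed future cone of $T_qM$. Replacing longer and longer initial pieces by radial segments, we deform it into the segment $[0,w]$ through causal curves. The space of causal curves from $0$ to $w$ is therefore connected. Those contained in $O$ form a non-empty, open and closed subset. ∎

### 2.2 Kasner spacetimes

For $p=(p_1,\dots,p_d)$ with $p_1\le\dots\le p_d<1$, let $K_p$ be $(0,\infty)\times\mathbb R^d$ with the metric
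$$g_p=-dt^2+\sum_jt^{2p_j}dx_j^2.$$
No field equations are imposed. In the standard frame $\partial_t,\ t^{-p_j}\partial_j$, the components of $dt$, $t\Gamma$ and $t^2\mathrm{Rm}$ are constant. Here $\Gamma$ denotes the connection coefficients and $\mathrm{Rm}$ the curvature tensor.

**Definition 2.4 (Types of exponents).** We call $p$

- a *pancake* if $p_1=\dots=p_{d-1}$ (this includes the isotropic case);
- *resonant* if $p_2=\dots=p_d=(1+p_1)/2$;
- *admissible* if it is neither.

An admissible $p$ is *degenerate* if $|1+p_1-2p_j|$ does not depend on $j\ge2$, and *generic* otherwise.

For degenerate $p$ we put
$$\mu:=|1+p_1-2p_d|>0,\qquad\kappa:=\tfrac12(1+p_1-\mu).$$
Since $p_1<p_d<1$, we have $\mu<1-p_1$, which is equivalent to
$$1-\kappa>\mu.\tag{3}$$
For generic $p$ we simply put $\mu:=1$ and $\kappa:=0$.

Let $\nu$ be a null geodesic with affine parameter $U$. In a parallel orthonormal frame of $\dot\nu^\perp/\dot\nu$, the Jacobi equation reads $Y''+A(U)Y=0$. We call $\nu$ *principal* if $A$ is everywhere a multiple of the identity. The trace-free part of $A$ consists of components of the Weyl tensor.

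**Lemma 2.5.** *Let $p$ be admissible. Then $K_p$ is nowhere conformally flat. If $K_p$ has a principal null geodesic, then $p$ is degenerate. Along that geodesic, $f=t^\kappa$ solves $f''+Af=0$, and $d(t^\mu)$ is a positive constant multiple of $f^{-2}dU$.*

*Proof.* Consider a null geodesic in the $x_i$-direction, with $dU=t^{p_i}dt$. For $j\ne i$ the field $t^{-p_j}\partial_j$ is parallel along it, and the Killing field $\partial_j$ is a Jacobi field. Hence $A$ is diagonal, with
$$A_{jj}=p_j(1+p_i-p_j)\,t^{-2-2p_i}=\tfrac14\big((1+p_i)^2-(1+p_i-2p_j)^2\big)t^{-2-2p_i}.$$
So the geodesic is principal if and only if $m:=|1+p_i-2p_j|$ is independent of $j\ne i$.

Suppose that it is principal and that $p_j\le p_i$ for some $j\ne i$. Then $m\ge1-p_i$. Each $p_l$ with $l\ne i$ equals $\frac12(1+p_i\pm m)$, and the plus sign would give $p_l\ge1$. Thus $p$ is a pancake, which is excluded. Consequently $i=1$ and $p_1<p_2$. In particular the $x_d$-direction is not principal, so the Weyl tensor vanishes nowhere.

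An arbitrary null geodesic has spatial velocity components $P_jt^{-p_j}$ in the standard frame, with constant momenta $P_j$. As $t\to0$, its direction converges to one belonging to the largest exponent $p_j$ with $P_j\ne0$. After a rotation among equal exponents, this is a coordinate direction. The condition on $A$ is a closed condition on directions and does not depend on $t$. If the geodesic is principal, the limiting direction is therefore the $x_1$-direction. Hence $P_j=0$ for $j\geq2$, and $p$ is degenerate. The last two claims follow from $\kappa(1+p_1-\kappa)=\frac14((1+p_1)^2-\mu^2)$ and $p_1-2\kappa=\mu-1$. ∎

### 2.3 Kasner-like singularities

**Definition 2.6 (Singular region).** A *singular region* of $(M,g)$ is an open set $M_0$ with $J^-(M_0)\subset M_0$, together with a smooth time function $T\colon M_0\to(0,\infty)$ that tends to $0$ along every past inextendible causal curve in $M_0$. A continuous conformal extension *passes through the singularity* if the image of one of these curves has a past endpoint in $\widetilde M$.

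Future singularities are treated by reversing the time orientation.

**Definition 2.7 (Deviation from $K_p$).** For $q\in M_0$, let $\Delta_p(q)$ be the infimum of all $\varepsilon>0$ for which some neighbourhood of $q$ in $M_0$ carries an orthonormal frame $(e_a)$, with coframe $(e^a)$, such that:

1. the closed ball of radius $1/\varepsilon$ about $q$ for the Riemannian metric $h=T^{-2}\sum_a e^a\otimes e^a$ is compact;
2. the components of $dT$, $T\Gamma$ and $T^2\mathrm{Rm}$ differ by at most $\varepsilon$ from their values in $K_p$.

This quantity is unchanged when $(g,T)$ is replaced by $(\lambda^2g,\lambda T)$. For small $\varepsilon$, the $h$-length of a causal curve is at most twice the change of $\log T$ along it. Hence, if $\Delta_p(q_k)\to0$ and $q_k'$ is causally related to $q_k$ with $|\log T(q_k')-\log T(q_k)|$ bounded, then $\Delta_p(q_k')\to0$.

## 3 Conformal extensions through Kasner-like singularities

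We begin with an example showing that curvature blow-up cannot decide our question. We then study the maps that an extension would produce, and finally show that they cannot exist.

### 3.1 A removable Weyl singularity

The following adapts the extension of two-dimensional cosmologies in [GL17].

**Example 3.1.** Let $p=(a,\dots,a,b)$ with $a\le b<1$, and put
$$v=x_d+\frac{t^{1-b}}{1-b},\qquad w=\frac{t^{1+b-2a}}{1+b-2a}.$$
Then
$$t^{-2a}g_p=-2\,dv\,dw+t^{2(b-a)}dv^2+dx_1^2+\dots+dx_{d-1}^2.$$
The determinant is $-1$, and $t^{2(b-a)}$ is a continuous function of $w\ge0$. The metric thus extends continuously to $w\le0$, and the null curves along which only $w$ varies acquire endpoints. If $a<b$, the formula for $A$ in Lemma 2.5 shows that the $x_1$-direction is not principal. The Weyl tensor of $g_p$ then blows up like $t^{-2}$.

### 3.2 Normal coordinates in boosted frames

For the rest of this section $p$ is admissible, and $u:=T^\mu$. In statements about sequences, the spacetime may depend on the index. Let $B\subset\mathbb R^n$ be the Euclidean ball of radius $10$ about $0$. Norms on tangent spaces are the Euclidean norms of the frames in Definition 2.7.

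**Lemma 3.2.** *There is $c=c(p)\in(0,1)$ with the following property. Let $\Delta_p(q_k)\to0$, and normalise $T(q_k)=1$. Let $F_k\colon\mathbb R^n\to T_{q_k}M$ be linear and time orientation preserving, with $F_k^*g=\lambda_k^2\eta$ and $\|F_k\|\le c$. Put $E_k=\exp_{q_k}\circ F_k$ and $G_k=\lambda_k^{-2}E_k^*g$. Then, on $B$ and for large $k$,*
$$|G_k-\eta|\le C\|F_k\|^2\le\tfrac1{100}.\tag{4}$$
*Along a subsequence, $\|F_k\|\to S$ and, uniformly on $B$,*
$$G_k\to G,\qquad T\circ E_k\to\theta>0,\qquad\frac{u\circ E_k-1}{\|F_k\|}\to\phi,$$
*with smooth limits. Suppose that $G$ is conformally flat on some open set. Then:*

1. *$\widehat G:=\theta^{-2\kappa}G$ is flat;*
2. *$d\phi$ is $\widehat G$-parallel, and $\phi$ increases strictly along timelike curves;*
3. *$S=0$ if $p$ is generic.*

*Proof.* Along the geodesic $r\mapsto E_k(r\xi)$, the function $T$ and the matrix $\Pi$ of parallel transport satisfy
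$$\dot T=dT(v),\qquad\dot\Pi=-\Gamma(v)\Pi,\qquad v=\Pi F_k\xi.$$
Up to errors tending to zero, this is the same closed system for $(T,\Pi)$ as in $K_p$. For small $c$ the solutions exist for $r\in[0,1]$, and $\Pi=\mathrm{id}+O(\|F_k\|)$. If $F_k\to F$, they converge uniformly to the solutions in $K_p$ with initial velocity $F\xi$.

Up to spatial orthogonal maps on both sides, $F_k$ is $\lambda_k$ times a boost with eigenvalues $\beta_k^{\pm1}$, where $\beta_k\ge1$. Its singular values are $\lambda_k\beta_k,\lambda_k,\dots,\lambda_k,\lambda_k/\beta_k$. The map $H_k:=\lambda_k^{-1}\Lambda^2F_k$ on bivectors therefore has norm $\|F_k\|$, however large the boost is. In the parallel frame $\Pi F_k$, the Jacobi equation is $j''+\mathcal R_kj=0$, where
$$\eta(\mathcal R_k\zeta,\zeta')=\mathrm{Rm}\big(\Pi H_k(\zeta\wedge\xi),\Pi H_k(\zeta'\wedge\xi)\big).$$
Moreover $G_k|_\xi(\zeta,\zeta)=\eta(j(1),j(1))$ for the solution with $j(0)=0$ and $j'(0)=\zeta$. This gives (4). Pass to a subsequence along which $F_k$, $H_k$, $F_k/\|F_k\|$ and the orthogonal factors converge. Then $\mathcal R_k$ converges uniformly to a smooth function $\mathcal R$ of $(r,\xi)$, and so $G_k$ converges to a smooth metric $G$. There are three cases.

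*Case 1: $F=0$.* Then $G=\eta$, $\theta=1$, $S=0$ and $\phi(\xi)=\mu\lim e^0(F_k\xi)/\|F_k\|$. This is a non-zero linear function which is positive on future timelike vectors.

*Case 2: $F$ is invertible.* Then $G$ is a constant multiple of $g_p$ in normal coordinates. By Lemma 2.5 it is nowhere conformally flat.

*Case 3: $F\ne0$ and $\lambda_k\to0$.* There is a null basis $\ell,\underline\ell,m_i$ of $\mathbb R^n$, with coordinates $\xi^+,\xi^-,\xi^i$, such that $F\xi=\xi^+\dot\nu(0)$ for a null geodesic $\nu$ of $K_p$. The limit of $H_k$ sends $\ell\wedge m_i$ to $\dot\nu(0)\wedge f_i$, where the $f_i$ are orthonormal and orthogonal to $\dot\nu(0)$. It annihilates the other basis bivectors. With $A$ the matrix of $\nu$, we get
$$\eta(\mathcal R\zeta,\zeta)=A_{ij}(r\xi^+)(\xi^+\zeta^i-\zeta^+\xi^i)(\xi^+\zeta^j-\zeta^+\xi^j).$$
The same Jacobi equations arise along the geodesics from the origin of the plane wave
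$$-2\,dU\,dV-A_{ij}(U)Y^iY^j\,dU^2+|dY|^2,$$
whose curvature is $A_{ij}(dU\wedge dY^i)\otimes(dU\wedge dY^j)$ with $dU\wedge dY^i$ parallel. Hence $G$ is this plane wave in normal coordinates, with $U=\xi^+$ and $\theta=t(\nu(U))$.

If $G$ is conformally flat on an open set, then $A$ is a multiple of the identity on an interval. By analyticity $\nu$ is principal. By Lemma 2.5, $p$ is degenerate and $f=\theta^\kappa$ solves $f''+Af=0$. The substitution $Y=fy$, $V=v+\frac12ff'|y|^2$ turns the plane wave into
$$f^2\big(-2f^{-2}dU\,dv+|dy|^2\big).$$
Thus $\widehat G$ is flat. Finally, $\phi=(\theta^\mu-1)/S$, so $d\phi$ is a positive multiple of the parallel null form $f^{-2}dU$. ∎

The proof of (4) uses only bounds on the connection and the curvature, so it applies near any point of a smooth spacetime. Taking $F(2\mathbf e)=\exp_a^{-1}b$ and using Lemma 2.3, we obtain in a strongly causal spacetime
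$$\mathrm{vol}_g\,J(a,b)=(\omega_n+o(1))\,\tau(a,b)^n\tag{5}$$
as $a\ll b$ converge to a common point. Here $\tau$ is the time separation and $\omega_n$ is the Minkowskian constant.

### 3.3 Almost conformal charts

**Definition 3.3 ($\varepsilon$-chart).** Let $\Psi$ be a continuous injection of an open subset of $\mathbb R^n$ into $M_0$, and put $\mathfrak m(Z):=\mathrm{vol}_g(\Psi(Z))$. We call $\Psi$ an *$\varepsilon$-chart* if:

- **(C1)** segments from $x$ to $y$ with $x<_{-\varepsilon}y$ are mapped to causal curves;
- **(C2)** if a curve from $x$ to $y\ne x$ is mapped to a causal curve, then $x<_\varepsilon y$;
- **(C3)** $\mathfrak m(D(x,2r))\le2^{n+1}\mathfrak m(D(x,r))$ for all sufficiently small $r$, locally uniformly in $x$.

It is a *Kasner $\varepsilon$-chart* if, in addition, $\Delta_p\circ\Psi\le\varepsilon$.

Charts are open maps, by invariance of domain. They remain charts after restriction, and after composition with translations and dilations of $\mathbb R^n$. We write $T$ and $u$ also for $T\circ\Psi$ and $u\circ\Psi$, and put $\widehat{\mathfrak m}:=T^{-n\kappa}\mathfrak m$.

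The homotopy argument in the next lemma is due to Sbierski [Sbi18a, Sbi18b].

**Lemma 3.4.** *Let $(M,g)$ be globally hyperbolic, and suppose that a continuous conformal extension passes through the singularity of $(M_0,T)$. Then there are coordinates on $\widetilde M$ in which $\Psi:=\iota^{-1}$ has the following properties. For every small $\varepsilon>0$ there is $r>0$ such that $\Psi$ is an $\varepsilon$-chart on the cone*
$$C_{\varepsilon,r}=\{x:0<_{-\varepsilon}x,\ x^0<r\}.$$
*The causal curve $\sigma(s):=\Psi(s\mathbf e)$, $s>0$, is past inextendible.*

*Proof.* Consider a continuous family of $\widetilde g$-causal curves with fixed endpoints, parametrised by an interval. If one of them lies in $\iota(M)$, then all do. Indeed, $\iota(M)$ is open, and the curves contained in it lie in the image of a fixed compact causal diamond.

Let $\gamma$ be the image of a past inextendible causal curve in $M_0$, with past endpoint $b$. Then $b\notin\iota(M)$. Choose coordinates near $b$ in which $\widetilde g$ is close to $\eta$ and $x^0$ increases along $\gamma$. Take $z$ on $\gamma$ so close to $b$ that $w:=z-\delta\mathbf e$, for some small $\delta>0$, satisfies $w<_{-1/2}z'$ for all $z'$ on $\gamma$ before $z$.

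Suppose that $[w,z]\subset\iota(M)$. Consider the curves that run straight from $w$ to $z'$ and then along $\gamma$ to $z$. By the first paragraph, all the points $z'$ lie in a compact subset of $\iota(M)$. This is impossible, as they converge to $b$.

Hence there is $b'\notin\iota(M)$ on $[w,z]$ with $(b',z]\subset\iota(M)$. Change coordinates affinely so that $b'=0$, $\widetilde g_0=\eta$, and this segment points along $\mathbf e$. Choose $r$ so small that $3r\mathbf e$ lies on the segment and $|\widetilde g-\eta|\le\varepsilon/10$ on $D(0,10r)$. For $x\in C_{\varepsilon,r}$ and small $s$, the broken segments from $s\mathbf e$ through $(x^0,\lambda\vec x)$ to $3x^0\mathbf e$, with $0\le\lambda\le1$, are timelike. Therefore $x\in\iota(M_0)$. Properties (C1) and (C2) follow from the bound on $\widetilde g-\eta$.

For (C3), let $x$ be close to a fixed point $x_*$ of the cone, let $\rho$ be small, and put $a_\pm=\Psi(x\pm\rho\mathbf e)$. By strong causality, $J(a_-,a_+)$ lies in a small neighbourhood of $\Psi(x_*)$. Its preimage lies between $D(x,(1-\varepsilon)\rho)$ and $D(x,(1+\varepsilon)\rho)$. The identity for lengths in Definition 1.1 gives
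$$\tau(a_-,a_+)=(1+O(\varepsilon))\,2\rho/\Omega(\Psi(x_*)).$$
By (5), $\mathfrak m(D(x,\rho))=(1+O(\varepsilon))\,\omega_n\big(2\rho/\Omega(\Psi(x_*))\big)^n$. This implies (C3) for small $\varepsilon$. ∎

The conformal factor does not appear again. In particular, we have no control over the radii for which (C3) holds. Obtaining such control is our next task.

### 3.4 Compactness and distortion

Let $c_0=c_0(p)>0$ be a small constant, fixed in the next proof. We call a pair $(x,r)$ *good* for a chart if $D(x,2r)$ lies in its domain and
$$\mathfrak m(D(x,2r))\le2^{n+1}\mathfrak m(D(x,r)),\qquad\operatorname*{osc}_{D(x,r)}\log T\le c_0.$$

**Proposition 3.5 (Compactness).** *Let $\mathcal U\subset\mathbb R^n$ be open and connected, and let $x_0\in\mathcal U$. Let $\Psi_k$ be Kasner $\varepsilon_k$-charts, with $\varepsilon_k\to0$, whose domains eventually contain every compact subset of $\mathcal U$. Assume:*

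**(G)** *for every compact $K\subset\mathcal U$ there is $r_K>0$ such that, for large $k$, all pairs $(x,r)$ with $x\in K$ and $r\le r_K$ are good.*

*Then, along a subsequence, the following hold.*

1. *There are constants $0<N_k\le T_k(x_0)^{n(1-\kappa)}$ such that $\widehat{\mathfrak m}_k/N_k\to P^{-n}dx$ weakly on $\mathcal U$, where $P$ is as in (1) and positive on $\mathcal U$.*
2. *We have $u_k/u_k(x_0)=1+S_k\phi_k$, where $0<S_k\to S<\infty$ and $\phi_k\to\phi$ locally uniformly. The form $d\phi$ is parallel for $P^{-2}\eta$, and $\phi$ increases strictly along timelike curves. Moreover $1+S\phi>0$.*
3. *If $p$ is generic, then $S=0$.*

*Proof.* We first work near one point of $\mathcal U$. After a fixed translation and dilation, this point is $0$, and all pairs $(x,r)$ with $x\in D(0,4)$ and $r\le4$ are good. Put $q_k=\Psi_k(-\mathbf e)$, and normalise $T(q_k)=1$.

*Step 1: Normalisation.* Let $W_k\subset T_{q_k}M$ be the ball of radius $10c$. The proof of Lemma 3.2, with $F_k=c\cdot\mathrm{id}$, shows that $d\exp_{q_k}$ is close to the identity on $W_k$.

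For $x\in D(0,2)$, consider the path that runs straight from $-\mathbf e$ to $-3\mathbf e$ and then straight to $x$. By (C1), its image has $h$-length at most $Cc_0$. If $c_0$ is small, these paths lift to $W_k$. We obtain a continuous map $\widetilde\Psi_k\colon D(0,2)\to W_k$ with
$$\exp_{q_k}\circ\widetilde\Psi_k=\Psi_k,\qquad\widetilde\Psi_k(-\mathbf e)=0,\qquad|\widetilde\Psi_k|\le c.$$
It satisfies (C1) and (C2) for the metric $\exp_{q_k}^*g$ and induces the same measure $\mathfrak m_k$.

An open set of points lies causally between $0$ and $w_k:=\widetilde\Psi_k(\mathbf e)$, so $w_k$ is timelike. Choose $F_k$ as in Lemma 3.2 with $F_k(2\mathbf e)=w_k$. Then $\|F_k\|\le|w_k|\le c$. We pass to the subsequence of that lemma and put $\Xi_k:=F_k^{-1}\circ\widetilde\Psi_k$.

We apply Lemma 2.3 twice: to $F_k(B)$, using (4), and to $\widetilde\Psi_k(D(0,2))$, using (C2). It follows that all causal curves in $W_k$ from $0$ to $w_k$ lie in both sets. Let $J_k$ be the causal diamond $J(0,2\mathbf e)$ of $(B,G_k)$. Then $J_k\subset\Xi_k(D(0,2))$ and
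$$D(0,1-\varepsilon_k)\subset\Xi_k^{-1}(J_k)\subset D(0,1+\varepsilon_k).\tag{6}$$
For distinct $x,y\in\Xi_k^{-1}(J_k)$, and with $\le$ the causal relation of $(B,G_k)$,
$$x<_{-\varepsilon_k}y\ \Longrightarrow\ \Xi_kx\le\Xi_ky\ \Longrightarrow\ x<_{\varepsilon_k}y.\tag{7}$$

*Step 2: The measures.* On $\Xi_k^{-1}(J_k)$, the measure $\lambda_k^{-n}\mathfrak m_k$ is the pull-back of $\mathrm{vol}_{G_k}$. By (4), the volume of $J_k$ is bounded above and away from zero. By (6) and doubling, $\lambda_k^{-n}\mathfrak m_k$ is bounded on $D(0,2)$ and bounded below on each fixed ball in it. A subsequence thus converges weakly to a locally doubling measure of full support.

This limit vanishes on light cones. Indeed, light cones are porous, so they have no density points, and the Lebesgue density theorem holds for doubling measures [Hei01, Ch. 1].

*Step 3: Equicontinuity.* Let $x_k\to x$ and $y_k\to y$ be sequences in $\Xi_k^{-1}(J_k)$, with $\Xi_kx_k\to\xi$ and $\Xi_ky_k\to\xi'$. We claim that
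$$x\ll y\ \Longrightarrow\ \xi\ll_G\xi'\ \Longrightarrow\ x\le y.\tag{8}$$
If $x\ll y$, then by Step 2 the $G_k$-diamonds between $\Xi_kx_k$ and $\Xi_ky_k$ have volume bounded below. Limits of $G_k$-causal curves are $G$-causal, so $J_G(\xi,\xi')$ has positive volume. This forces $\xi\ll_G\xi'$. The second implication follows from (7), because timelike curves are stable under uniform perturbations of the metric.

Now let $x=y\in D:=D(0,1)$, and suppose that $\xi\ne\xi'$, say with $\xi^0\le\xi'^{\,0}$. By (8), $0\ll_G\xi\ll_G2\mathbf e$. Choose a small ball $O$ near $\xi$ whose closure lies in $I_G(\xi,2\mathbf e)$. By (4), we can arrange that for large $k$ it misses the $G_k$-causal future of $\Xi_ky_k$. For large $k$ it also lies in $J_k$ and in the future of $\Xi_kx_k$.

By (7), every $z\in\Xi_k^{-1}(O)$ satisfies $x_k<_{\varepsilon_k}z$ but not $y_k<_{-\varepsilon_k}z$. These sets therefore lie in shrinking neighbourhoods of the light cone of $x$. By Step 2, their $\lambda_k^{-n}\mathfrak m_k$-measure tends to zero. But this measure equals $\mathrm{vol}_{G_k}(O)$, a contradiction. Thus the $\Xi_k$ are equicontinuous on compact subsets of $D$, and a subsequence converges locally uniformly to a map $\Xi\colon D\to B$.

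*Step 4: The limit is conformal.* By (8), $x\ll y$ implies $\Xi x\ll_G\Xi y$, which implies $x\le y$. So $\Xi$ is injective, hence open. Since $\ll_G$ is an open relation, $\Xi x\ll_G\Xi y$ in fact implies $x\ll y$.

If $\Xi x\ll_G\xi\ll_G\Xi y$, then $\Xi_k^{-1}(\xi)$ subconverges to a point $z\in J(x,y)\subset D$ with $\Xi z=\xi$. Hence $\Xi(D)$ contains all timelike curves between its points, and $\Xi^{-1}_k\to\Xi^{-1}$ pointwise on $\Xi(D)$. By Theorem 2.1, $\Xi$ is a smooth conformal diffeomorphism onto $(\Xi(D),G)$.

So $G$ is conformally flat on an open set, and the conclusions of Lemma 3.2 apply. By Theorem 2.2, $\Xi^*\widehat G=P^{-2}\eta$ with $P$ as in (1). By dominated convergence, $\lambda_k^{-n}\widehat{\mathfrak m}_k\to\Xi^*\mathrm{vol}_{\widehat G}=P^{-n}dx$. Undoing the normalisation of $T$, we obtain the three assertions on $D$, with base point $-\mathbf e$ and with
$$N_k=\lambda_k^nT(q_k)^{n(1-\kappa)},\qquad S_k=\|F_k\|.$$

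*Step 5: Globalisation.* Cover $\mathcal U$ by countably many such diamonds, the first having lower vertex $x_0$, and take a diagonal subsequence. The limit measures are non-zero and the limit functions are non-constant on every open set. So the normalising constants of overlapping diamonds have ratios with finite positive limits. As $\mathcal U$ is connected, the constants of the first diamond work everywhere. The local polynomials $P$ then agree on overlaps, hence coincide. Finally, $1+S\phi>0$ because $\log T$ has locally uniformly bounded oscillation. ∎

**Theorem 3.6 (Distortion).** *There are $\varepsilon_0,c_1>0$, depending only on $p$, such that for every Kasner $\varepsilon_0$-chart on $D(x,R)$ all pairs $(x,r)$ with $r\le c_1R$ are good. In particular, assumption (G) in Proposition 3.5 always holds.*

*Proof.* We may take $x=0$ and $R=1$. For $y\in D(0,\frac12)$, let $\rho(y)$ be the supremum of all $r\le\frac18$ such that $(y,r')$ is good for every $r'\le r$. By (C3) and the continuity of $T$, the function $\rho$ has a positive lower bound on compact sets.

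If the theorem fails, there are Kasner $\frac1k$-charts with $\rho(0)\le k^{-2}$. Start at $y=0$. Whenever $D(y,k\rho(y))$ contains a point at which $\rho<\rho(y)/2$, move to that point. The total displacement is at most $2/k$, so the process stops, at a point $y_k$.

Translate $y_k$ to $0$ and rescale so that $\rho(y_k)$ becomes $1$. All pairs $(y,r)$ with $y\in D(0,k)$ and $r<\frac12$ are now good, while some pair $(0,r_k)$ with $r_k\in[1,2]$ is not.

Apply Proposition 3.5 with $\mathcal U=\mathbb R^n$. The polynomial $P$ has no zero, so it is constant, and $\phi$ is a non-constant affine function. From $1+S\phi>0$ we get $S=0$. The oscillation of $\log T$ on bounded sets therefore tends to zero, and suitable multiples of $\mathfrak m_k$ converge to Lebesgue measure. Hence $(0,r_k)$ is good for large $k$, a contradiction. ∎

### 3.5 Behaviour at a vertex

Theorem 3.6 controls a chart at scales comparable to the distance from the boundary of its domain. We now follow it through all scales towards a vertex. Let
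$$D_\varepsilon:=\{x:0<_{-\varepsilon}x<_{-\varepsilon}2\mathbf e\}.$$
For a chart on $D_\varepsilon$ and large $j$, put
$$m_j:=\widehat{\mathfrak m}\big(I(2^{-j}\mathbf e,2^{1-j}\mathbf e)\big)^{2/n},\qquad\delta_j:=u(2^{1-j}\mathbf e)-u(2^{-j}\mathbf e),$$
$$a_j:=\Big(\log_2\frac{m_j}{m_{j+1}},\ \log_2\frac{\delta_j}{\delta_{j+1}}\Big)\in\mathbb R^2.$$
Let $\Lambda:=\{(i,b)\in\mathbb Z^2:i\le2,\ b\ne0\}$. Given $\alpha\in(0,\frac12)$, we call $j$ *steady* if $a_j$ and $a_{j+1}$ lie within $\alpha$ of one and the same point of $\Lambda$, in the maximum norm.

**Lemma 3.7.** *For every $\alpha\in(0,\frac12)$ there are $\varepsilon>0$ and $J,N\in\mathbb N$ such that, for every Kasner $\varepsilon$-chart on $D_\varepsilon$, all but at most $N$ indices $j\ge J$ are steady.*

*Proof.* Take Kasner $\varepsilon_k$-charts on $D_{\varepsilon_k}$ with $\varepsilon_k\to0$, and indices $j_k\to\infty$. After dilation by $2^{j_k}$, Proposition 3.5 applies with $\mathcal U=I^+(0)$. Write $P(s)$ and $\phi(s)$ for the values of the limits at $s\mathbf e$.

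The polynomial $P(s)$ has real roots and is positive for $s>0$, so its coefficients are non-negative. By Theorem 2.2, $P(s)\phi(s)$ is a polynomial of degree at most two. Hence
$$\phi(s')-\phi(s)=\frac{(s'-s)\,Q(s,s')}{P(s)P(s')},\qquad Q(s,s')=q_0+q_1(s+s')+q_2ss'.$$
As $\phi$ is strictly increasing, $Q>0$ for distinct $s,s'>0$. It follows that $q_0,q_1,q_2\ge0$.

By (2), suitable multiples of $m_{j_k+l}$ and $\delta_{j_k+l}$ converge to the values at $s=2^{-l}$ of
$$m(s)=\frac{s^2}{P(s)P(2s)},\qquad\delta(s)=\frac{s\,Q(s,2s)}{P(s)P(2s)}.$$
The function
$$Z(s):=\frac{\delta(s)}{m(s)^2}=\frac{P(s)P(2s)\,Q(s,2s)}{s^3}$$
is a Laurent polynomial with non-negative coefficients. By the Cauchy–Schwarz inequality, $Z(1)Z(\frac14)\ge Z(\frac12)^2$, with equality only if $Z$ is a monomial.

In the case of equality, $P(s)$ and $Q(s,2s)$ are monomials. Then $m\propto s^i$ and $\delta\propto s^b$, with integers $i\le2$ and $b$. Moreover $b\ne0$, since otherwise the rational function $\phi$ would grow logarithmically.

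Put $\chi(a',a''):=2a'-a''$ and $\chi_j:=\chi(a_j)$. Then $\chi_j$ is the binary logarithm of the ratio of consecutive values of $\delta_j/m_j^2$. We have shown that every sequence as above has a subsequence along which $(a_{j_k},a_{j_k+1})$ converges to a pair $(a,\tilde a)$ satisfying
$$\chi(\tilde a)\ge\chi(a),\quad\text{with equality only if }a=\tilde a\in\Lambda.\tag{9}$$

Arguing by contradiction, we deduce the following for $\varepsilon$ small and $j\ge J$ large. First, $|\chi_j|\le L$ for a constant $L$. Second, there is $\beta>0$ such that $\chi_{j+1}>\chi_j+\beta$ whenever $j$ is not steady.

Choose a finite set $\mathcal Y\subset[-L,L]\setminus\mathbb Z$ that meets every open subinterval of length $\beta$. After decreasing $\varepsilon$ and increasing $J$, we never have $\chi_j\ge y\ge\chi_{j+1}$ with $y\in\mathcal Y$. Otherwise a limit would satisfy $\chi(a)=\chi(\tilde a)=y\notin\mathbb Z$, contrary to (9).

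Thus every non-steady step crosses some level in $\mathcal Y$ upwards, and no level is crossed twice. We can take $N=\#\mathcal Y$. ∎

**Corollary 3.8.** *There are $\varepsilon,J,C$ such that every Kasner $\varepsilon$-chart on $D_\varepsilon$ satisfies*
$$\sum_{j\ge J}\delta_j\le C\sup_{j\ge J}\delta_j.$$
*The same holds at the upper vertex, with $s\mathbf e$ replaced by $(2-s)\mathbf e$ and the sign of $\delta_j$ reversed.*

*Proof.* Take $\alpha=\frac14$. There are at most $N+1$ maximal runs of steady indices. Along each run the point of $\Lambda$ is fixed. So either $\delta_j/\delta_{j+1}\ge\sqrt2$ throughout the run, or $\delta_j/\delta_{j+1}\le1/\sqrt2$ throughout. Summing geometric series gives the estimate. At the upper vertex, the proof of Lemma 3.7 applies with $\mathcal U=I^-(0)$ and the functions $P(-s\mathbf e)$ and $-\phi(-s\mathbf e)$. ∎

### 3.6 The inextendibility theorem

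We can now state and prove the main result. For a curve $\sigma$, we write $J^+(\sigma)$ for the union of the causal futures of its points.

**Theorem 3.9.** *There are constants $\varepsilon_p>0$, one for each generic $p$, with the following property. Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $n\ge4$ with a singular region $(M_0,T)$. Suppose that every past inextendible causal curve $\sigma$ in $M_0$ satisfies one of the following conditions.*

- **(O)** *For some generic $p$, we have $\liminf\Delta_p<\varepsilon_p$ along $\sigma$ as $T\to0$.*
- **(Q)** *For some admissible $p$, we have $\Delta_p(q)\to0$ as $T(q)\to0$ with $q\in J^+(\sigma)\cap M_0$.*

*Then no continuous conformal extension of $(M,g)$ passes through the singularity.*

*Proof.* It suffices to show that a curve $\sigma(s)=\Psi(s\mathbf e)$ as in Lemma 3.4 satisfies neither condition.

*Condition (O).* Fix a generic $p$, so that $u=T$, and suppose that no constant $\varepsilon_p$ works. For each $k$ there is then such a curve $\sigma_k$ with arbitrarily small parameters $s_k$ at which $\Delta_p(\sigma_k(s_k))<1/k$. Choose $s_k$ so small that $s_k\mathbf e$ lies in the cone of Lemma 3.4 for $\varepsilon=1/k$. Choose $s_k'<s_k$ with $T(\sigma_k(s'_k))=\frac12T(\sigma_k(s_k))$.

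Translate and dilate so that $s_k'\mathbf e$ and $s_k\mathbf e$ become $0$ and $2\mathbf e$, and normalise $T$. By the remark after Definition 2.7, we obtain Kasner $\varepsilon_k$-charts on $D_{\varepsilon_k}$ with $\varepsilon_k\to0$. They extend continuously to the vertices, with
$$T_k(0)=\tfrac12,\qquad T_k(2\mathbf e)=1.$$

By Theorem 3.6 and Proposition 3.5(3), the oscillation of $T_k$ tends to zero on compact subsets of $I(0,2\mathbf e)$. The same results, applied after dilation by $2^{j_k}$, show that $\delta_{j_k}\to0$ for all sequences $j_k\to\infty$. Hence $\sup_{j\ge J}\delta_j\to0$ as $k\to\infty$, at both vertices.

By Corollary 3.8, the increase of $T_k$ along the two end pieces of the axis tends to zero. So does its increase along the compact middle piece. Thus $T_k(2\mathbf e)-T_k(0)\to0$, a contradiction.

*Condition (Q).* For generic $p$, condition (Q) implies (O). So let $p$ be degenerate. By (3), we can fix $\alpha\in(0,\frac12)$ with
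$$2(1-\alpha)\frac{1-\kappa}{\mu}>2+\alpha.\tag{10}$$
The images of the cones $C_{\varepsilon,r}$ lie in $J^+(\sigma)$, and $T\to0$ uniformly on them as $r\to0$. After a dilation, $\Psi$ is therefore a Kasner $\varepsilon$-chart on $D_\varepsilon$, with $\varepsilon$ as in Lemma 3.7. All large $j$ are steady, so $a_j$ stays within $\alpha$ of a single point $(i,b)\in\Lambda$.

Since $u\to0$ along $\sigma$, we have $u(2^{-j}\mathbf e)=\sum_{l>j}\delta_l<\infty$. This forces $b\ge1$. Together with $i\le2$, it gives
$$u(2^{-j}\mathbf e)\le C\,2^{-(1-\alpha)j},\qquad m_j\ge C^{-1}2^{-(2+\alpha)j}.$$
On the other hand, Proposition 3.5(1) applies to the dilations of $\Psi$ by $2^{j_k}$ for every sequence $j_k\to\infty$, with $\mathcal U=I^+(0)$ and $x_0=\mathbf e$. The bound on $N_k$ yields
$$m_j\le C\,T(2^{-j}\mathbf e)^{2(1-\kappa)}=C\,u(2^{-j}\mathbf e)^{2(1-\kappa)/\mu}.$$
As $j\to\infty$, these three estimates contradict (10). ∎

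## 4 Applications

We now verify the hypotheses of Theorem 3.9 for the standard models of spacelike singularities.

### 4.1 Kasner and Schwarzschild spacetimes

**Corollary 4.1.** *If $p$ is not resonant, then $K_p$ has a continuous conformal extension through $t=0$ if and only if $p_1=\dots=p_{d-1}$. No non-flat vacuum Kasner spacetime has such an extension.*

*Proof.* The metric $h$ is complete on $K_p$, so $\Delta_p\equiv0$ for $T=t$. The first claim follows from Theorem 3.9 and Example 3.1.

In the non-flat vacuum case, $\sum p_j=\sum p_j^2=1$ and $p_1<0<p_d<1$. A pancake would have $p_d=1-(d-1)p_1>1$. Resonant exponents with sum $1$ have $\sum p_j^2=(d^2-2d+5)/(d+1)^2<1$. Hence $p$ is admissible. ∎

**Corollary 4.2.** *In any continuous conformal extension of the maximal analytic Schwarzschild spacetime of positive mass and dimension $n\ge4$, no causal curve along which $r\to0$ acquires an endpoint.*

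*Proof.* By time reversal it suffices to consider the white hole region $M_0$. There
$$g=-dT^2+f\,dz^2+r^2g_{S^{d-1}},\qquad f=(r_h/r)^{d-2}-1,\qquad T=\int_0^rf^{-1/2}\,dr.$$
As $T\to0$, the functions $r$ and $f^{1/2}$ are asymptotic to multiples of $T^{2/d}$ and $T^{2/d-1}$, and these asymptotics may be differentiated.

Use the frame formed by $\partial_T$, $f^{-1/2}\partial_z$, and $r^{-1}$ times a local orthonormal frame of the sphere. The connection and curvature of the sphere contribute $O(T/r)=o(1)$ to $T\Gamma$ and $T^2\mathrm{Rm}$. Balls of bounded $h$-radius project to sets of vanishing diameter in the sphere. Hence $\Delta_p\to0$ uniformly as $T\to0$, for $p=(\frac2d-1,\frac2d,\dots,\frac2d)$. These are non-flat vacuum exponents, so (Q) holds. ∎

For $\Omega\equiv1$, these two corollaries recover the inextendibility through the singularity proved in [Sbi18a] and [Mie24].

### 4.2 Big bangs without symmetry

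Consider a smooth solution of $\mathrm{Ric}=d\psi\otimes d\psi$ on $(0,1)\times\mathbb T^d$, with $g=-\mathsf N^2dt^2+g_t$. Vacuum solutions are included. Let $e_0=\mathsf N^{-1}\partial_t$, and let $e_I=e_I^i\partial_i$ be a spatial orthonormal frame with $g(\nabla_{e_0}e_I,e_J)=0$. Denote its spatial connection coefficients by $\gamma$, and put $\mathsf K_{IJ}=g(\nabla_{e_I}e_0,e_J)$.

Fournodavlos, Rodnianski and Speck [FRS23] consider data that are close, in a high Sobolev norm, to those of a Kasner solution with $p_I+p_J-p_L<1$ for all $I<J$ and all $L$. They prove that the past development has the above form and that, for some $\varsigma<1$,
$$|e_I^i|+|e_I\mathsf N|+|e_I\psi|+\|\gamma\|_{C^1(\mathbb T^d)}\le Ct^{-\varsigma},\qquad\|t\mathsf K\|_{C^1(\mathbb T^d)}\le C.\tag{11}$$
Moreover, uniformly as $t\to0$,
$$\mathsf N\to1,\qquad t\mathsf K\to\mathsf K^\infty,\qquad\operatorname{tr}\mathsf K^\infty=1,\tag{12}$$
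where $\mathsf K^\infty$ is uniformly close to $\operatorname{diag}(p)$.

**Corollary 4.3.** *Suppose that (11) and (12) hold and that the eigenvalues of $\mathsf K^\infty(z)$ are admissible for every $z\in\mathbb T^d$. Then no continuous conformal extension passes through $t=0$. This applies to all sufficiently small smooth perturbations in [FRS23] of a Kasner solution with admissible exponents.*

*Proof.* Take $T=t$. By (11), a past inextendible causal curve $\sigma$ converges spatially to a point $z$. The points of $J^+(\sigma)$ at time $t$, and balls of bounded $h$-radius about them, lie within coordinate distance $O(t^{1-\varsigma})$ of $z$. Rotate the frame by a constant matrix so that $\mathsf K^\infty(z)=\operatorname{diag}(p')$.

The connection coefficients are $\mathsf K$, $\gamma$ and $e_I\log\mathsf N$. So $dt$ and $t\Gamma$ converge to their values in $K_{p'}$. By (11), the spatial curvature is $O(t^{-2\varsigma})$ and the spatial covariant derivative of $\mathsf K$ is $O(t^{-1-\varsigma})$. The Gauss and Codazzi equations then give the convergence of $t^2\mathrm{Rm}_{IJLM}$ and $t^2\mathrm{Rm}_{0IJL}$.

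The components $\mathrm{Rm}_{0I0J}$ are determined by these and by $\mathrm{Ric}_{IJ}=O(t^{-2\varsigma})$. Since $\sum p'_j=1$, also $\mathrm{Ric}_{IJ}=0$ in $K_{p'}$, so they converge as well. Thus (Q) holds. The last claim follows because admissibility is an open condition. ∎

The corollary covers open sets of Einstein–scalar field solutions for $d\ge3$ and open sets of vacuum solutions for $d\ge10$.

### 4.3 Mixmaster singularities

We use the following results of Ringström [Rin01, §§1, 5, 15, 18]. A vacuum Bianchi IX development consists of an expanding and a contracting phase, each ending in a singularity. Suppose that it is not of Taub–NUT type. In the Wainwright–Hsu variables, its limit set towards either singularity is compact, connected and invariant. It is contained in the union of the Kasner circle and the type II orbits, and it contains at least three non-flat points of the Kasner circle. Each type II orbit joins a non-flat Kasner point to its image under the Kasner map.

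**Corollary 4.4.** *Let $(M,g)$ be a maximal globally hyperbolic vacuum Bianchi IX development that is not of Taub–NUT type. Then every continuous conformal extension is trivial, that is, $\iota(M)=\widetilde M$.*

*Proof.* We first show that the limit set contains a Kasner point with three distinct exponents. Otherwise its non-flat Kasner points are among the three permutations $Q_1,Q_2,Q_3$ of $(-\frac13,\frac23,\frac23)$. The Kasner map sends these to three different flat points. By invariance, the limit set then lies in the union of the closures of the three corresponding type II orbits, which are disjoint. Being connected, it contains only one $Q_i$, a contradiction.

Let $p$ be the exponents of such a point. They are generic: degeneracy would require $p_2=p_3$ or $p_2+p_3=1+p_1$, and the latter means $p_1=0$.

Let $M_0$ be the expanding phase, and let $T$ be the inverse of the trace of the second fundamental form of the homogeneous slices. By Raychaudhuri's equation, this is a singular region. In the standard left-invariant frame, the components of $dT$, $T\Gamma$ and $T^2\mathrm{Rm}$ are continuous functions of the Wainwright–Hsu variables. Kasner points are equilibria, so the solution stays arbitrarily close to $p$ on arbitrarily long intervals of $\log T$. As the slices are compact, $\liminf\Delta_p=0$ along every past inextendible causal curve. Thus (O) holds, and likewise in the future.

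Finally, suppose that $b\in\partial\iota(M)$. In coordinates near $b$ in which $\widetilde g$ is close to $\eta$, choose $z\in\iota(M)$ and $w$ with $w<_{-1/2}b$ and $w<_{-1/2}z$. One of the timelike segments $[w,b]$ and $[w,z]$ has one end in $\iota(M)$ and the other outside. Up to its first exit from $\iota(M)$, it is the image of a past or future inextendible causal curve and has an endpoint. This contradicts Theorem 3.9. ∎

The Taub–NUT developments extend smoothly across Cauchy horizons, so the exception is necessary.

## 5 Outlook

Our classification leaves the resonant exponents $p_2=\dots=p_d=(1+p_1)/2$ undecided. They do not occur in vacuum. For them $\mu=0$, the role of $u$ is taken by $\log T$, and the positivity used in Theorem 3.6 is lost. We also do not know which singularities that are only asymptotic to a pancake admit an extension as in Example 3.1.

The proof uses the extension only through properties (C1)–(C3), and these make sense when the extension is a Lorentzian pre-length space. It would be interesting to find synthetic curvature conditions that produce such charts at a boundary point. This would show that the conformal boundaries envisaged in [MMSZ25] distinguish black hole singularities from null infinity.
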